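\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{palatino}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\pf}{{\em Proof: }}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\p}{\partial}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\norm}[1]{\left\|{#1}\right\|}

\begin{document}

\title{GENERIC LOSS OF SMOOTHNESS NEAR STEADY EULER FLOWS IN DIMENSION THREE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 35Q31, 76E30; Secondary: 37C20, 53D10}
\keywords{Euler equations; nonlinear instability; vortex line;
inertial wave; Reeb field}

\begin{abstract}
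Arbitrarily close to any smooth steady Euler flow on a closed
Riemannian three-manifold, we find an open set of initial velocities
whose generic member generates a solution unbounded in $H^s$ (for each
integer $s\geq6$). In particular, no steady flow is Lyapunov stable in
these norms. The proof rests on a new instability criterion, in which a
hyperbolic vortex line of the initial velocity replaces the hyperbolic
streamline of Friedlander--Vishik. For Beltrami flows, the vortex line
comes from contact topology.
\end{abstract}

\maketitle

% ************************************************************************
\section{Introduction and statement of results}
% ************************************************************************

Yudovich conjectured that an ideal fluid loses smoothness as time goes
on. Solutions whose derivatives grow without bound should form a
substantial set, large enough to contain arbitrarily small disturbances
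of every steady flow \cite{Y,MSY}. In two dimensions there are now
generic results of this kind, due to Drivas, Elgindi and Jeong near
stable steady flows \cite{DEJ} and to Alazard and Said \cite{AS}. In
three dimensions, Friedlander, Strauss and Vishik \cite{FSV} showed that
a steady flow with unstable spectrum is nonlinearly unstable in $H^s$.
Their theorem leaves out the linearly stable flows, and it gives
departure from a small neighborhood rather than unbounded growth. The
constructions of singular solutions \cite{El,ABC} concern particular
initial data.

We prove the three-dimensional form of Yudovich's assertion about steady
flows in all Sobolev spaces of large integer order. There is no
hypothesis on the metric, on the steady flow, or on its linearization.

{\bf Main Theorem:}
{\em
Let $M$ be a closed, connected, oriented Riemannian three-manifold and
let $s\geq6$ be an integer. Every $H^s$ neighborhood of a smooth steady
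Euler flow on $M$ contains a nonempty open set in which the generic
initial velocity generates a solution unbounded in $H^s$. The same holds
near every divergence-free $u\in H^s$ for which
$\langle u,\curl u\rangle$ is nowhere zero, and near every smooth
divergence-free field whose vorticity has a zero or a closed line.
}

Here $H^s$ is the Sobolev space of divergence-free vector fields, and a
property is {\em generic} in an open set if it holds on a countable
intersection of dense open subsets. A solution of the Euler equations
\begin{equation}
\label{eq_euler}
  \p_tu+\nabla_uu=-\nabla p \quad;\quad \nabla\cdot u=0
\end{equation}
is {\em unbounded} if its $H^s$ norm has infinite supremum on its maximal
forward interval of existence. Blow-up in finite time is thus one way of
being unbounded.

Our strategy comes from Etnyre and Ghrist \cite{EG}. They view a
nonvanishing curl eigenfield as a Reeb field, use contact topology to
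force a hyperbolic closed streamline for a generic metric, and deduce
linear instability from the short-wave criterion of \cite{FV,LH}. We keep
the metric fixed, take the initial velocity as the generic parameter, and
look for the hyperbolic orbit among the {\em vortex lines}. These are
carried along by the fluid, so the orbit survives for as long as the
solution does, however far the solution wanders. (Invariants of vortex
lines were used in \cite{KKP,CT} to show that the Euler flow is not
mixing.) Most of the paper is devoted to the criterion which this
requires.

{\bf Instability Criterion:}
{\em
In the open set $\U\subset H^s$ of velocities whose vorticity has a
hyperbolic zero or a hyperbolic closed line, the generic solution is
unbounded.
}

The proof runs as follows. By Baire's theorem, used as in
\cite{Ha,DEJ}, it is enough to rule out a ball of initial data whose
solutions share a common bound. For such a ball, the classical short-wave
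analysis shows that the particle flows are uniformly Lipschitz. We then
exploit a slower effect. A short wave with wave vector $\xi$ has
frequency $\pm\langle\omega,\xi\rangle/|\xi|$ relative to the fluid,
where $\omega$ is the vorticity. If $\xi\perp\omega$ and $|\xi|\approx N$,
the wave creeps along a vortex line with speed of order $1/N$, and its
wave vector is transported by the flow {\em of the vorticity}. A
hyperbolic vortex line therefore shortens the wave by an arbitrarily
large factor, which is incompatible with the bound. Focusing of this kind
is familiar from the linear theory of inertial wave attractors \cite{CS}.

The difficulty is that the wave needs a time of order $N$, and over such
times the perturbed solution need not resemble the unperturbed one. We
never compare the two. Instead we magnify the perturbed solution near a
moving vortex line and obtain a linear wave equation in one space
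variable. Its coefficients are only measurable in time, and they depend
on the perturbation. We deal with this by launching many waves at once
and counting dimensions.

Two limitations should be stated. Growth is measured in $H^s$, whereas
Yudovich spoke of the vorticity gradient itself. Also, we obtain
genericity in the closure of $\U$, and we do not prove that this closure
is all of $H^s$. We return to both points in Section~\ref{sec_conc}.

% ************************************************************************
\section{Bounded solutions}
\label{sec_bounded}
% ************************************************************************

In this section we fix notation, state the principal technical result,
and estimate the particle flows.

% ------------------------------------------------------------------------
\subsection{Vortex lines}
\label{sec_lines}
% ------------------------------------------------------------------------

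Let $g$ be the metric and $\mu$ its volume form. The vorticity
$\omega=\curl u$ is defined by $\iota_\omega\mu=d\alpha$, where
$\alpha:=\iota_ug$. If $u$ solves (\ref{eq_euler}) and $\phi_t$ is its
particle flow, then
\begin{equation}
\label{eq_frozen}
  \omega(t)=(\phi_t)_*\,\omega(0).
\end{equation}
We use the standard local theory in $H^s$ \cite{EM}. Solutions depend
continuously on their data, and they can be continued, with whatever
smoothness they have initially, as long as the $H^s$ norm stays bounded.
Consequently the set
\[
  \B_R:=\{u(0)\in H^s: u\text{ exists and }
  \norm{u(t)}_{H^s}\leq R\text{ for all }t\geq0\}
\]
is closed. Note that $H^s\subset C^4$, since $s\geq6$.

\begin{thm}
\label{thm_criterion}
No smooth field in $\U$ is an interior point of $\B_R$.
\end{thm}

The proof takes up this section and the next. We argue by contradiction,
so suppose that $u_0\in\U$ is smooth and that $\B_R$ contains the ball of
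radius $2\delta$ about $u_0$. Let $\F$ be the family of smooth solutions
whose data lie within $\delta$ of $u_0$.

Let $\psi^z$ be the flow of $\omega_0:=\curl u_0$. The hyperbolic zero or
closed line is a saddle, because $\psi^z$ preserves volume. Choose a point
$x_0$ on its unstable manifold but off the zero or closed line itself, and
choose a nonzero covector at $x_0$ conormal to the unstable manifold. This
covector annihilates $\omega_0$. When it is transported by $\psi^z$, its
length $\kappa(z)$ satisfies
\begin{equation}
\label{eq_kappa}
  \kappa(z)\leq Ce^{\lambda z}\qquad(z\leq3)
\end{equation}
for some $\lambda>0$.

Parametrize a small disc transverse to $\omega_0$ at $x_0$ by
$y\mapsto\Gamma(y,0)$, with $\Gamma(0,0)=x_0$, and put
$\Gamma(y,z):=\psi^z(\Gamma(y,0))$. We may arrange that
$\Gamma^*\mu=dy_1\wedge dy_2\wedge dz$ and that the chosen covector is
$dy_1$. The vortex line through $x_0$ is not closed. Hence $\Gamma$ is an
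embedding near $\{0\}\times I$ for each compact interval $I$.

We identify $\xi\in\R^2\setminus\{0\}$ with the covector
$\xi_1dy_1+\xi_2dy_2$. Its kernel is spanned by
\[
  e_1:=(-\xi_2,\xi_1,0),\qquad e_2:=(0,0,1).
\]
For an inner product $G$ on $\R^3$, let $P[G,\xi]$ be the inverse of the
Gram matrix $\big(G(e_i,e_j)\big)$. Put $\xi_0:=(1,0)$ and
\[
  P_0(z,\xi):=P[\Gamma^*g(0,z),\xi],\qquad P_0(z):=P_0(z,\xi_0).
\]
The determinant of the Gram matrix is the squared length of $\xi$ in the
metric $\Gamma^*g$, so $\det P_0(z)=\kappa(z)^{-2}$. Since $e_1$ and $e_2$
are transported by $\psi^z$, both $P_0$ and $\kappa$ vary by a bounded
factor on any interval of length one. Finally, let
\[
  S:=\begin{pmatrix}0&-i\\ i&0\end{pmatrix},\qquad S^*=S,\quad S^2=1.
\]
The Hermitian form $b^*Sb$ is invariant under $SL(2,\R)$. Diagonalizing
$P_0(z)$, we find
\begin{equation}
\label{eq_S}
  |b^*Sb|\leq\kappa(z)\,b^*P_0(z)b\qquad(b\in\C^2),
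\end{equation}
and equality is attained with either sign of $b^*Sb$.

From now on, constants $C$ may depend on the objects fixed so far, but
not on the parameters $D$, $n$ and $N$ introduced below. Constants $C_D$
may also depend on $D$.

% ------------------------------------------------------------------------
\subsection{Particle flows}
% ------------------------------------------------------------------------

The first lemma is a nonlinear version of the short-wave criterion.
Compare \cite{Koch} in two dimensions and \cite{VV} in three.

\begin{lem}
\label{lem_lip}
There is a $K$ such that $|d\phi_t|\leq K$ and $|d\phi_t^{-1}|\leq K$ for
all solutions in $\F$ and all $t\geq0$.
\end{lem}
\pf
Fix $u\in\F$ and a time $t$. Take a smooth phase $\Theta_0$ without
critical points in a small ball, and an amplitude
$b_0\perp\nabla\Theta_0$ supported in that ball. Let
$\Theta:=\Theta_0\circ\phi_t^{-1}$ and $\xi:=\nabla\Theta$, and let $b$
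solve
\begin{equation}
\label{eq_amplitude}
  \p_tb+\nabla_ub=-\nabla_bu
  +2\frac{\langle\xi,\nabla_bu\rangle}{|\xi|^2}\,\xi .
\end{equation}
Then $b\perp\xi$. The divergence-free field
\[
  v_N:=\operatorname{Re}\,\curl\Big(\frac{i\,\xi\times b}{N|\xi|^2}\,
  e^{iN\Theta}\Big)=\operatorname{Re}\,(be^{iN\Theta})+O(1/N)
\]
solves the linearized Euler equation up to a gradient and an error of
size $O(1/N)$ in $L^2$. This is the computation of \cite{FV,LH}, to which
curvature contributes only terms of the size of the error.

Normalize $\int|\nabla\Theta_0|^{2s}|b_0|^2=\delta^2$. For large $N$ the
datum $u(0)+N^{-s}v_N(0)$ lies in $\B_R$. Write its solution as $u+v$. On
$[0,t]$ we have $\norm{v}_{H^s}\leq2R$ and, by the energy inequality,
$\norm{v}_{L^2}=O(N^{-s})$. Interpolation gives
$\norm{\nabla v}_{L^\infty}\to0$, so $\nabla_vv$ is $o(N^{-s})$ in $L^2$.
A second use of the energy inequality gives $N^sv-v_N\to0$ in $L^2$. Now
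pair $\nabla^sv$ with $e^{-iN\Theta}$ times a smooth tensor field and
integrate by parts. In the limit we obtain
\[
  \int|\xi(t)|^{2s}|b(t)|^2\leq CR^2 .
\]
Shrink the support of $b_0$ to a point. It follows that
$|\xi(t)|^s|b(t)|\leq C$ along every particle path, for all unit initial
vectors $b(0)\perp\xi(0)$.

Let $b_1,b_2$ be solutions of (\ref{eq_amplitude}) which start as an
orthonormal basis of $\xi(0)^\perp$. The trace of $-\nabla u$ on
$\xi^\perp$ equals
$\langle\xi,\nabla_\xi u\rangle/|\xi|^2=-\frac{d}{dt}\log|\xi|$.
Hence $|b_1\wedge b_2|\,|\xi|$ is constant, and
$1\leq C|\xi(t)|^{1-2s}$. This bounds $d\phi_t^{-1}$. The bound on
$d\phi_t$ follows because the determinant is one.
\qed

The obvious estimate for second derivatives is now $O(t)$. We need
slightly more.

\begin{lem}
\label{lem_second}
As $N\to\infty$, we have
$\sup_{0\leq t\leq N}\norm{\nabla^2\phi_t}_{L^\infty}=o(N)$, uniformly
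over $\F$.
\end{lem}
\pf
Along a particle path $\phi_t(x)$, use the coordinates
$y\mapsto\exp_{\phi_t(x)}(d\phi_t\,y)$ with $y\in T_xM\cong\R^3$. In them
the particles obey
\[
  \dot y=Q(t)(y,y)+O(|y|^3),
\]
where $Q(t)$ is a bounded vector-valued quadratic form. Moreover
$\nabla^2\phi_t(x)=2\,d\phi_t\int_0^tQ$. By Lemma~\ref{lem_lip}, the flow
of this equation between any two times is bi-Lipschitz on a ball of fixed
radius, with a uniform constant.

Suppose the lemma fails along a sequence $N\to\infty$. Put $Y=Ny$ and
$\tau=t/N$. A subsequence of the forms $Q(N\tau)$ converges weak-$*$ in
$L^\infty(0,1)$ to some $\bar Q\neq0$. The rescaled flows converge locally
uniformly to the flow of $dY/d\tau=\bar Q(\tau)(Y,Y)$, which is therefore
uniformly bi-Lipschitz on all of $\R^3$. Choose a Lebesgue point
$\tau_0\in(0,1)$ with $Q_0:=\bar Q(\tau_0)\neq0$ and rescale once more,
replacing $(\tau,Y)$ by $(\tau_0+\epsilon\tau,Y/\epsilon)$. Letting
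$\epsilon\to0$, we find that the flow $\Phi_\tau$ of the autonomous field
$Q_0(Y,Y)$ is uniformly bi-Lipschitz for all $\tau\in\R$.

By homogeneity, $\Phi_\tau(rY)=r\Phi_{r\tau}(Y)$. Differentiation at $r=1$
gives
\[
  d\Phi_\tau(Y)\,Y=\Phi_\tau(Y)+\tau\,d\Phi_\tau(Y)\,Q_0(Y,Y).
\]
The first two terms are bounded in $\tau$, and so is $d\Phi_\tau^{-1}$.
Hence $Q_0=0$, a contradiction.
\qed

% ************************************************************************
\section{Inertial waves}
\label{sec_waves}
% ************************************************************************

Let $D\geq5$ and set
\[
  I:=[-D-3,3],\qquad J:=[-2,2],\qquad
  \sigma(z):=2K^2\int_{-\infty}^z\kappa,\qquad T:=\sigma(3).
\]
By (\ref{eq_kappa}), $T$ is finite, and it does not depend on $D$. We
launch waves from the interval $(-D,-D+1)$, where $\kappa$ is small, and
observe them in $J$.

% ------------------------------------------------------------------------
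\subsection{A wave equation along the vortex line}
% ------------------------------------------------------------------------

\begin{prop}
\label{prop_wave}
Let $f_1,\dots,f_n\in C_c^\infty((-D,-D+1);\C^2)$ and
\[
  E:=\sum_j\int\kappa^{2s}f_j^*P_0f_j\,dz .
\]
There are a measurable real symmetric matrix function $P$ on
$[0,4T]\times I$ and weak solutions $\beta_j\in L^2([0,4T]\times I;\C^2)$
of
\begin{equation}
\label{eq_wave}
  \p_\tau\beta=S\,\p_z(P\beta)
\end{equation}
with $\beta_j(0)=f_j$, such that:
\begin{enumerate}
\item[(a)] $(2K^2)^{-1}P_0(z)\leq P(\tau,z)\leq2K^2P_0(z)$;
\item[(b)] for $k\leq3$, $|\p_z^kP|\leq C_D$ on $I$ and
$|\p_z^kP|\leq C$ on $J$;
\item[(c)] $\sum_j\norm{\beta_j}^2_{L^2([0,4T]\times I)}\leq C_DE$ and
$\sum_j\norm{\beta_j}^2_{L^2([0,4T]\times J)}\leq CE$.
\end{enumerate}
\end{prop}

The matrix $P$ may depend on the $f_j$. What matters is that it is the
same for all $j$.

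\pf
By linearity we may scale the $f_j$ so that $E$ is a fixed small multiple
of $\delta^2$. Throughout the proof $D$ and the $f_j$ are fixed and
$N\to\infty$. A hat denotes the Fourier transform in a variable
$Y\in\R^2$.

{\em Step 1: the perturbation.}
Choose $\theta\in C_c^\infty(\R^2)$ with $\int|\theta|^2=1$. Take its
support in $|\xi-\xi_0|<1/4$, and so small that $P_0(z,\xi)$ is within a
factor $2$ of $P_0(z)$ for $\xi\in\operatorname{supp}\theta$ and $z\in I$.
Write $f_j=(f_{j1},f_{j2})$. Let $\pi_j(Y,z)$ be the real covector field,
Schwartz in $Y$, whose components satisfy
\[
  \hat\pi_j=\theta(\xi)\big(f_{j1}(z)\,|\xi|^{-2}e_1+f_{j2}(z)\,e_2\big)
  \qquad\text{for }\xi_1\geq0 .
\]
Thus $(\hat\pi_j\cdot e_1,\hat\pi_j\cdot e_2)=\theta f_j$ there. By
Lemma~\ref{lem_second} there is a sequence $L_N\to\infty$ with
\begin{equation}
\label{eq_LN}
  \frac{L_N}{N}\Big(1+\sup_\F\sup_{t\leq4TN}
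  \norm{\nabla^2\phi_t}_{L^\infty}\Big)\to0 .
\end{equation}
Put $y^j:=(jL_N/N,0)$. Let $\chi$ be a cutoff supported in the unit disc
and equal to one near the origin. In the coordinates $\Gamma$, define the
1-form
\[
  \gamma_N:=N^{1-s}\sum_j\chi\big(3N(y-y^j)/L_N\big)\,
  \pi_j\big(N(y-y^j),z\big).
\]
The summands have disjoint supports. In computing
$\norm{d\gamma_N}^2_{H^{s-1}}$, only the terms with $s$ derivatives on the
variable $Y=N(y-y^j)$ survive in the limit. By Plancherel's theorem the
limit is a fixed multiple of
\[
  \sum_j\iint(\det P_0(z,\xi))^{-s}\,|\theta(\xi)|^2\,
  f_j^*P_0(z,\xi)f_j\,d\xi\,dz\leq CE .
\]
Add to $u_0$ the field dual to the coexact part of $\gamma_N$. Its $H^s$
norm is at most $C\norm{d\gamma_N}_{H^{s-1}}$, so for large $N$ we obtain
a solution $u\in\F$, with vorticity $\omega$ and particle flow $\phi_t$.

For $k\leq3$, the difference $\omega(0)-\omega_0$ is $O(N^{2-s+k})$ in
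$C^k$. Let $\Gamma_N$ be obtained by flowing $\Gamma(\cdot,0)$ along
$\omega(0)$. It obeys the same estimates relative to $\Gamma$, it equals
$\Gamma$ for $z\in J$, and $\Gamma_N^*\mu=dy_1\wedge dy_2\wedge dz$.

{\em Step 2: a moving frame.}
Fix $j$, and define
\[
  X:=\phi_t\Gamma_N(y^j,z),\qquad A:=\p_y(\phi_t\Gamma_N)(y^j,z),\qquad
  \Psi_t(y,z):=\exp_X(Ay).
\]
By (\ref{eq_frozen}),
\[
  \p_zX=\omega(X),\quad\nabla_zA=(\nabla\omega)A,\quad
  \p_tX=u(X),\quad\nabla_tA=(\nabla u)A .
\]
Recall that $u$ is bounded in $C^4$ and $\omega$ in $C^3$. Together with
Lemma~\ref{lem_lip}, these equations show that $\Psi_t$ is an immersion of
$\{|y|\leq r\}\times I$, for some $r=r(D)>0$, with bounded multiplicity
and with $d\Psi_t^{-1}$ bounded. They also show that $\Psi_t$ and
$\p_t\Psi_t$ have bounded derivatives of all orders in $y$ and up to order
three in $z$. All these bounds are uniform in $t$ and $N$, and over $J$
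they are independent of $D$.

Write $\Psi_t^*\mu=\rho\,dy_1\wedge dy_2\wedge dz$ and $G:=\Psi_t^*g$, and
put
\[
  \Xi:=d\Psi_t^{-1}\p_t\Psi_t,\qquad U:=\Psi_t^*u-\Xi,\qquad V:=\rho U,
  \qquad W:=\rho\,(\Psi_t^*\omega-e_2).
\]
Thus $U$ is the velocity relative to the frame, and $e_2=\p_z$. The fields
$U,V$ are bounded in $L^2_zH^s_y$, and $W$ is bounded in
$L^2_zH^{s-1}_y$. The functions $\rho$, $\p_t\rho$, $G$ and $\Xi$ have
bounded $y$-derivatives of all orders. On the axis $y=0$ we have $\rho=1$.

Near the axis, the map $F_t:=\Psi_t^{-1}\phi_t\Gamma_N(y^j+\cdot,\cdot)$
agrees with the identity to first order in $y$. It satisfies
$\p_tF_t=U\circ F_t$ and $\p_zF_t=(\Psi_t^*\omega)\circ F_t$. Consequently
\begin{equation}
\label{eq_taylor}
  U=Q(t,z)(y,y)+O(|y|^3),\qquad W=O(|y|^2),\qquad
  \p_t\p_y^2F_t|_{y=0}=2Q,
\end{equation}
where $Q$ and $\p_zQ$ are bounded. Since
$|\p_y^2F_t|\leq C_D(1+|\nabla^2\phi_t|)$ on the axis,
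Lemma~\ref{lem_second} gives
\begin{equation}
\label{eq_Qweak}
  Q_N(\tau,z):=Q(N\tau,z)\to0\quad\text{weak-$*$ in }
  L^\infty([0,4T]\times I).
\end{equation}

The forms $\Psi_t^*\mu$ and $\Psi_t^*d\alpha$ are transported by $U$.
Write $\N^k(U,W):=U^kW-W^kU$ and $a:=\Psi_t^*\alpha$. With the Euclidean
operators in the coordinates $(y_1,y_2,z)$, we get
\begin{gather}
\label{eq_exact1}
  \p_tW+\sum_{k=1}^3\p_k\,\N^k(U,W)=\p_zV,\qquad
  \nabla\cdot V=-\p_t\rho,\\
\label{eq_exact2}
  W=\nabla\times a-\rho e_2,\qquad a=\rho^{-1}GV+G\Xi .
\end{gather}

{\em Step 3: magnification.}
Extend all these functions to $y\in\R^2$ by a cutoff which equals one for
$|y|\leq r/2$. Write $f^\sharp(\tau,Y,z):=f(N\tau,Y/N,z)$. Let $\Pi$ be a
smooth Fourier cutoff in $Y$, with symbol equal to one near $0$ and
supported in $|\xi|\leq1/5$. The Sobolev bounds of Step 2 show that
\[
  w:=N^{s-2}(1-\Pi)W^\sharp,\quad v:=N^{s-1}(1-\Pi)V^\sharp,\quad
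  v':=N^{s-1}(1-\Pi)U^\sharp
\]
are bounded in $L^2(\R^2\times I)$, uniformly in $\tau$ and $N$.

Our test functions are Schwartz in $Y$, are $C^1$ in $z$ with support in
the interior of $I$, and have $Y$-spectrum in the annulus
$1/2\leq|\xi|\leq2$. Write $f\simeq f'$ if the pairing of $f-f'$ with a
test function tends to zero, uniformly in $\tau\in[0,4T]$ and uniformly on
bounded sets of test functions. We use three observations.
\begin{itemize}
\item A function in the range of $\Pi$, or a product of two such
functions, pairs to zero with every test function.
\item If all $y$-derivatives of $f$ are bounded, then $(1-\Pi)f^\sharp$ is
smaller than any power of $1/N$.
\item The errors caused by the cutoff are supported in $|Y|\geq rN/2$, so
their pairings are smaller than any power of $1/N$.
\end{itemize}
We have
\[
  N^s\N^k(U^\sharp,W^\sharp)=\N^k(N^2U^\sharp,w)
  +N\,\N^k(v',\Pi W^\sharp)+N^s\N^k(\Pi U^\sharp,\Pi W^\sharp).
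\]
By (\ref{eq_taylor}), $N^2U^\sharp=Q_N(Y,Y)+O(|Y|^3/N)$ and
$\Pi W^\sharp=O((1+|Y|^2)/N^2)$. So the left side is
$\simeq\N^k(Q_N(Y,Y),w)$. Now multiply the two equations
(\ref{eq_exact1}) by $N^{s-1}$ and $N^{s-2}$ respectively. A
$y$-derivative brings a factor $N$, while a $z$-derivative, once moved
onto the test function, does not. Hence
\begin{equation}
\label{eq_resc1}
  \p_\tau w\simeq\p_zv-\sum_{k=1}^2\p_{Y_k}\N^k(Q_N(Y,Y),w),\qquad
  \nabla_Y\cdot v\simeq0 .
\end{equation}
Put $G_N(\tau,z):=G(N\tau,0,z)$. Then
$(\rho^{-1}G)^\sharp=G_N+O(|Y|/N)$, and the first two observations give
$N^{s-1}(\rho^{-1}G)^\sharp\,\Pi V^\sharp\simeq0$ and
$N^{s-1}(G\Xi)^\sharp\simeq0$. Thus $N^{s-1}a^\sharp\simeq G_Nv$, and
(\ref{eq_exact2}) becomes
\begin{equation}
\label{eq_resc2}
  w\simeq\nabla_Y\times(G_Nv).
\end{equation}

For $\xi$ in the annulus, let $S\beta^N$ be the pair of coordinates, in
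the basis $(e_1,e_2)$, of the Euclidean projection of $\hat w$ to
$\ker\xi$. For any vector $x$,
\[
  i\xi\times(G_Nx)=-iG_N(x,e_2)\,e_1+iG_N(x,e_1)\,e_2 .
\]
Furthermore, $x$ is determined by $\xi\cdot x$, $G_N(x,e_1)$ and
$G_N(x,e_2)$, through a matrix which is smooth in $\xi$ and bounded in
$C^3_z$. Such multipliers preserve bounded sets of test functions. So
(\ref{eq_resc1}) and (\ref{eq_resc2}) show that, up to $\simeq$, the
vector $\hat v$ lies in $\ker\xi$ and has coordinates $P_N\beta^N$, where
$P_N:=P[G_N,\xi]$.

{\em Step 4: the limit.}
By (\ref{eq_resc1}), the pairings of $w$ with test functions are
equicontinuous in $\tau$. Pass to a subsequence along which $\hat w$
converges weakly in $L^2$ on the annulus times $I$, uniformly in $\tau$,
and along which $P_N\to P$ weak-$*$. Let $\beta_j$ be the limit of
$\beta^N$.

We may pass to the limit in the products. Indeed, if $\vartheta$ is a
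smooth test function, the functions $P_N(\tau)\hat\vartheta$ lie in a
compact subset of $L^2$. Their pairings with $\beta^N-\beta_j$ therefore
tend to zero uniformly in $\tau$, and the remaining term converges by
weak-$*$ convergence. The same argument and (\ref{eq_Qweak}) remove the
term containing $Q_N$. Thus $\beta_j$ solves (\ref{eq_wave}), with $\xi$
as a parameter.

At $t=0$, the contribution of $\omega_0$ to $W$ has bounded
$y$-derivatives of all orders, so it is negligible. Also
$\Gamma^{-1}\Psi_0(Y/N,z)=(y^j+Y/N,z)+o(1/N)$ locally uniformly in $Y$,
and its differential tends to the identity. Hence
$w(0)\simeq\nabla_Y\times\pi_j$. That is, $\beta_j(0)=\theta(\xi)f_j$ on
the support of $\theta$.

The matrix $G_N$ is the value of $(\phi_t\Gamma_N)^*g$ at $(y^j,z)$. By
(\ref{eq_LN}), the matrices for different $j$ differ by $o(1)$ uniformly,
so $P$ is independent of $j$. For $\xi\in\operatorname{supp}\theta$,
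property (a) follows from Lemma~\ref{lem_lip}. Property (b) holds because
$G_N$ involves only $X$, $\omega(X)$ and $A$.

{\em Step 5: the bounds.}
Let $I'$ be $I$ or $J$, and fix $\tau$ and $\ell>0$. For large $N$ the $n$
tubes $\Psi_t(\{|y|\leq\ell/N\}\times I)$ are disjoint, because their axes
are at distance at least $L_N/(C_DN)$ from one another. Put
$Z_j:=N^{s-2}\p_{Y_1}^{s-1}W^\sharp$, where $W$ is the field of the $j$th
frame. Then
\[
  \sum_j\norm{Z_j}^2_{L^2(\{|Y|\leq\ell\}\times I')}
  =\sum_j\norm{\p_{y_1}^{s-1}W}^2_{L^2(\{|y|\leq\ell/N\}\times I')}
  \leq C_{I'}R^2+o(1).
\]
Here $C_I=C_D$ and $C_J=C$, and neither depends on $n$ or $\ell$. On the
annulus, $\hat Z_j=(i\xi_1)^{s-1}\hat w$. Take weak limits, let
$\ell\to\infty$, and integrate in $\tau$. Since $E$ is a fixed multiple of
$\delta^2$, we obtain, with new constants,
\[
  \int_{\operatorname{supp}\theta}\sum_j\Big(
  \norm{\beta_j}^2_{L^2([0,4T]\times J)}
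  +C_D^{-1}\norm{\beta_j}^2_{L^2([0,4T]\times I)}\Big)\,d\xi\leq CE .
\]
For almost every fixed $\xi$, the equation and the initial condition hold
in the variables $(\tau,z)$. Choose such a $\xi$ at which
$\theta(\xi)\neq0$ and the integrand is at most $CE|\theta(\xi)|^2$.
Dividing the $\beta_j$ by $\theta(\xi)$ completes the proof.
\qed

% ------------------------------------------------------------------------
\subsection{Arrival of the waves}
% ------------------------------------------------------------------------

We now show that Proposition~\ref{prop_wave} cannot hold for large $D$.
By (\ref{eq_S}) and (a),
\begin{equation}
\label{eq_speed}
  |b^*Sb|\leq\sigma'(z)\,b^*P(\tau,z)b\qquad(b\in\C^2).
\end{equation}
This says that waves cross $I$ in time less than $T$. What needs proof is
that they do not lose too much of their size on the way.

Put $\kappa_0:=\kappa(-D)$, and fix $b\in\C^2$ with $b^*P_0(-D)b=1$ and
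$b^*Sb=-\kappa_0$. Fix a nonzero $\chi_0\in C_c^\infty(0,1)$. For
$1\leq j\leq n$, let $\eta_j$ be the derivative of $\chi_0(n(z+D)-j+1)$,
normalized in $L^2$. The $\eta_j$ have disjoint supports. A unit vector
$\eta$ in their span satisfies $\norm{\eta}_{H^1}\leq Cn$, and it has a
primitive $\tilde\eta$ supported in $(-D,-D+1)$. By scaling and
interpolation,
\begin{equation}
\label{eq_eta}
  \norm{\tilde\eta}_{L^2}\leq C/n,\qquad
  \norm{\eta}^2_{H^{-1/2}}\geq1/(Cn).
\end{equation}

Apply Proposition~\ref{prop_wave} to $f_j:=\eta_jb$, for which
$E\leq Cn\kappa_0^{2s}$. Taking linear combinations, we associate to each
$\eta$ a solution $\beta$ of (\ref{eq_wave}) with $\beta(0)=\eta b$. It
has a potential $B\in H^1([0,4T]\times I)$, linear in $\eta$, defined by
\[
  \p_zB=\beta,\qquad\p_\tau B=SP\beta,\qquad B(0)=\tilde\eta\,b .
\]
Write $\norm{\cdot}_I$ and $\norm{\cdot}_J$ for the $L^2$ norms on
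$[0,2T]\times I$ and $[0,2T]\times J$.

The next lemma selects a wave which keeps a frequency of order $n$. It
uses the classical device of treating $z$ as the evolution variable (see,
e.g., \cite{Zu}), which needs no regularity of $P$ in $\tau$.

\begin{lem}
\label{lem_select}
For each $n\geq4$ there is a unit vector $\eta$ for which
\[
  \norm{\beta}_J+n\norm{B}_J\leq C\kappa_0^s,\qquad
  \norm{\beta}_I+n\norm{B}_I\leq C_D .
\]
\end{lem}
\pf
By (c), we can choose $z_0\in J$ such that
$\sum_j\norm{\beta_j(\cdot,z_0)}^2_{L^2(0,4T)}\leq Cn\kappa_0^{2s}$ and
such that $\p_\tau B=SP\beta$ holds on the line $z=z_0$. Divide $[0,4T]$
into $\lfloor n/4\rfloor$ equal intervals, and require $B(\cdot,z_0)$ to
have mean zero on each of them. This puts at most $n/2$ linear conditions
on $\eta$. The nonnegative Hermitian form
\[
  \kappa_0^{-2s}\norm{\beta}_J^2
  +\kappa_0^{-2s}\norm{\beta(\cdot,z_0)}^2_{L^2(0,4T)}
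  +C_D^{-1}\norm{\beta}_I^2
\]
has trace at most $Cn$. It is therefore at most $C$ on some unit vector
satisfying the conditions. For this vector the bounds on $\beta$ hold, and
Poincar\'e's inequality on the small intervals gives
\begin{equation}
\label{eq_poincare}
  \norm{B(\cdot,z_0)}_{L^2(0,4T)}\leq C\kappa_0^s/n .
\end{equation}

To propagate this bound in $z$, we use the identity
\[
  \p_z(B^*PB)=\p_\tau(B^*SB)+B^*(\p_zP)B .
\]
Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,3T]$
and to $0$ on $[4T,\infty)$. Put
\[
  \mathcal{E}(z):=\int_0^{4T}\zeta\big(\tau+|\sigma(z)-\sigma(z_0)|\big)
  \,B^*PB\,d\tau .
\]
Differentiate in the direction leading away from $z_0$, and integrate by
parts in $\tau$. The terms containing $\zeta'$ add up to
$\int\zeta'\,(\sigma'B^*PB\mp B^*SB)\,d\tau$, which is nonpositive by
(\ref{eq_speed}). So this derivative of $\mathcal{E}$ is at most
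$C_D\mathcal{E}+|B(0,z)|^2$ on $I$. On $J$, where $B(0,z)=0$, it is at
most $C\mathcal{E}$. The weight in $\mathcal{E}$ equals one for
$\tau\leq2T$. Gronwall's inequality, (\ref{eq_poincare}) and
(\ref{eq_eta}) now give the bounds on $B$.
\qed

\begin{lem}
\label{lem_arrive}
The solution chosen in Lemma~\ref{lem_select} satisfies
\[
  \frac{\kappa_0}{Cn}\leq C\norm{\beta}_J\norm{B}_J+C_Dn^{-3/2}.
\]
\end{lem}
\pf
The point is that, half a derivative below $\beta$, Equation
(\ref{eq_wave}) has an approximate conservation law whose flux has a sign.
Let $\Lambda:=(1-\p_z^2)^{1/2}$ on $\R$, with symbol $\langle k\rangle$.
We need two facts.

First, $\Lambda^{-1/2}$ is pseudolocal. If an $H^{-1}$ distribution is
supported at positive distance from a set, its image under
$\Lambda^{-1/2}$ is bounded in $L^2$ on that set by its $H^{-1}$ norm.

Second, for a matrix function $P\in H^3(\R)$,
\begin{equation}
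\label{eq_comm}
  \norm{\Lambda^{-1/2}\p_z(P\Lambda^{1/2}q)-P\p_zq-\tfrac12(\p_zP)q}_{L^2}
  \leq C\norm{P}_{H^3}\norm{q}_{H^{-1}} .
\end{equation}
To see this, note that on the Fourier side the operator on the left has
kernel equal to a constant times
\[
  \Big(k\langle k\rangle^{-1/2}\langle l\rangle^{1/2}-l-\tfrac12(k-l)\Big)
  \hat P(k-l).
\]
The bracket is $O(\langle k-l\rangle^2/\langle l\rangle)$. This follows
from Taylor's formula when $|k-l|\leq\langle l\rangle/2$, and it is
immediate otherwise. Young's inequality then gives (\ref{eq_comm}).

Take a cutoff $\chi_1$ supported in the interior of $I$ and equal to one
on $[-D-2,2]$. Extend $P$ from a neighborhood of its support to a
compactly supported function of $z$, keeping the bounds (b). Put
$q:=\Lambda^{-1/2}(\chi_1\beta)$. Then $q\in L^2_\tau H^{1/2}_z$ and
$\p_\tau q\in L^2_\tau H^{-1/2}_z$, so $q$ is continuous in $\tau$ with
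values in $L^2$. Since $\beta=\p_zB$, Lemma~\ref{lem_select} shows that
$\chi_1\beta$ and $\chi_1'SP\beta$ have norm at most $C_D/n$ in
$L^2([0,2T];H^{-1})$. By interpolation, $q$ has norm at most $C_Dn^{-1/2}$
in $L^2([0,2T]\times\R)$. By the two facts above,
\[
  \p_\tau q=S\big(P\p_z+\tfrac12\p_zP\big)q+\varrho,\qquad
  \norm{\varrho}_{L^2([0,2T]\times[-D-1,1])}\leq C_D/n,
\]
where $\p_zP$ acts by multiplication. Put $h:=-q^*Sq$ and $e:=q^*Pq$. On
$[0,2T]\times[-D-1,1]$ we obtain
\begin{equation}
\label{eq_action}
  \p_\tau h+\p_ze=-2\operatorname{Re}(q^*S\varrho),\qquad
  |h|\leq\sigma'e,
\end{equation}
and the right side of the equation has $L^1$ norm at most $C_Dn^{-3/2}$.

Let $\zeta_1$ be smooth and nondecreasing, equal to $0$ below
$\sigma(-D-1)$ and to $1$ above $\sigma(-D-\frac12)$. Let $\zeta_2$ be
smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,\infty)$. The weight $\Phi:=\zeta_1(\sigma(z)-\tau)\,\zeta_2(z)$ is
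supported in $-D-1\leq z\leq1$ for $\tau\geq0$, and it vanishes at
$\tau=T$. Moreover,
\[
  h\,\p_\tau\Phi+e\,\p_z\Phi
  =\zeta_1'\zeta_2\,(\sigma'e-h)+\zeta_1\zeta_2'\,e\geq-|\zeta_2'|\,e .
\]
Testing (\ref{eq_action}) against $\Phi$ therefore gives
\begin{equation}
\label{eq_flux}
  \int(\Phi h)(0,z)\,dz\leq C\int_0^T\!\!\int_0^1|q|^2\,dz\,d\tau
  +C_Dn^{-3/2}.
\end{equation}

On the left, $h(0)=\kappa_0|\Lambda^{-1/2}\eta|^2$, and $\Phi(0,z)=1$ on
$[-D-\frac12,0]$. By (\ref{eq_eta}) and pseudolocality, the left side is
at least $\kappa_0/(Cn)-C_Dn^{-2}$. On the right, take a cutoff $\chi_2$
supported in $J$ and equal to one near $[0,1]$. On $[0,T]\times[0,1]$,
pseudolocality shows that $q$ differs from $\Lambda^{-1/2}(\chi_2\beta)$
by at most $C_D/n$ in $L^2$. Finally,
\[
  \int_0^T\norm{\chi_2\beta}_{H^{-1/2}}^2d\tau\leq
  \int_0^T\norm{\chi_2\beta}_{L^2}\norm{\chi_2\beta}_{H^{-1}}d\tau
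  \leq C\norm{\beta}_J\norm{B}_J .
\]
Substituting these estimates into (\ref{eq_flux}) proves the lemma.
\qed

{\em Proof of Theorem~\ref{thm_criterion}:}
Lemmas~\ref{lem_select} and~\ref{lem_arrive} give
$\kappa_0\leq C\kappa_0^{2s}+C_Dn^{-1/2}$ for all $n\geq4$. Letting
$n\to\infty$, we get $\kappa(-D)^{2s-1}\geq1/C$, with $C$ independent of
$D$. For large $D$ this contradicts (\ref{eq_kappa}).
\qed

% ************************************************************************
\section{Contact topology}
\label{sec_contact}
% ************************************************************************

It remains to produce hyperbolic vortex lines. By the Hodge theorem, any
$C^\infty$-small exact perturbation of the 2-form
$\iota_\omega\mu=d\alpha$ comes from a $C^\infty$-small divergence-free
perturbation of $u$. We may therefore perturb the vorticity directly.

% ------------------------------------------------------------------------
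\subsection{Closed vortex lines}
% ------------------------------------------------------------------------

We use two known results. Taubes \cite{Ta} proved that the Reeb field of
every contact form on a closed oriented three-manifold has a closed orbit.
Zehnder \cite{Ze} proved that an area-preserving surface map with an
elliptic fixed point can be perturbed near that point, by a
$C^\infty$-small area-preserving perturbation, so as to have hyperbolic
periodic points there.

\begin{lem}
\label{lem_closure}
A smooth divergence-free field $u$ is a $C^\infty$ limit of fields in $\U$
in each of the following cases:
\begin{enumerate}
\item[(i)] $\omega=\curl u$ has a zero or a closed line;
\item[(ii)] $\langle u,\omega\rangle$ is nowhere zero;
\item[(iii)] $u$ is a steady Euler flow.
\end{enumerate}
\end{lem}
\pf
(i) At a zero of $\omega$, a small exact perturbation can keep the zero
and add any small traceless matrix to the linearization. So we can make
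the zero hyperbolic. Along a closed line, take a flow box in which
$d\alpha=dy_1\wedge dy_2$. The exact perturbations $d(H\,dz)$, with $H$
supported in the box, realize all small area-preserving perturbations of
the return map supported near its fixed point. We first make that point
hyperbolic or elliptic. In the elliptic case we then apply Zehnder's
theorem.

(ii) We have $\alpha\wedge d\alpha=\langle u,\omega\rangle\mu$, so
$\alpha$ is a contact form. Its Reeb field spans the kernel of $d\alpha$
and is thus a rescaling of $\omega$. Taubes's theorem reduces this case to
(i).

(iii) By (i) we may assume that $\omega$ has no zeros. The steady equation
reads $\iota_ud\alpha=-d(p+\frac12|u|^2)$, so $p+\frac12|u|^2$ is a first
integral of $\omega$. If it is constant, then $u=f\omega$ for a smooth
function $f$, and $f$ is a first integral of $\omega$ because both fields
are divergence-free. If $f$ is constant too, then $f\neq0$ and we are in
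case (ii).

In the remaining cases $\omega$ has a nonconstant first integral. A
component of a regular level is a torus, since it is oriented and carries
a nonvanishing vector field. Near it, use the first integral as a normal
coordinate $r$, with the torus at $r=0$. Then $d\alpha=dr\wedge\nu_r$,
where each $\nu_r$ is a closed nonvanishing 1-form on $T^2$. Choose a
small closed 1-form $\nu'$ such that $\nu_0+\nu'$ has rational periods.
Add $d(r\chi(r)\nu')$ to $d\alpha$, where $\chi$ is a cutoff equal to one
near $0$. The new vortex lines on $r=0$ are the leaves of
$\ker(\nu_0+\nu')$, and these are closed. Again (i) applies.
\qed

% ------------------------------------------------------------------------
\subsection{Proof of main theorem}
% ------------------------------------------------------------------------

\begin{thm}
For each integer $s\geq6$, the generic initial velocity in $\U$ generates
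an unbounded solution. The closure of $\U$ in $H^s$ contains all the
fields listed in the Main Theorem.
\end{thm}
\pf
Hyperbolic zeros and closed lines persist under $C^1$ perturbations of the
vorticity, so $\U$ is open. Smooth fields are dense in $\U$. By
Theorem~\ref{thm_criterion}, the closed set $\B_R$ therefore has no
interior points in $\U$. A solution which is not unbounded exists for all
$t\geq0$, and its datum lies in $\B_R$ for some integer $R$. The first
assertion follows. The second follows from Lemma~\ref{lem_closure}, since
the condition that $\langle u,\curl u\rangle$ be nowhere zero is open and
smooth fields are dense.
\qed

This proves the Instability Criterion. Intersecting $\U$ with a
neighborhood of the given field proves the Main Theorem.

% ************************************************************************
\section{Conclusions and questions}
\label{sec_conc}
% ************************************************************************

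The Main Theorem applies to flows which are stable in the energy norm. If
$u_*$ is a Killing field, such as a constant field on a flat torus or the
Hopf field on the round $S^3$, then $\norm{u(t)-u_*}_{L^2}$ is conserved.
The nearby unbounded solutions stay close to $u_*$ in energy for as long
as they exist, and their growth takes place entirely at small scales. Our
argument does not say whether they blow up in finite time, and it gives no
rate of growth.

The perturbations we use are small in $H^s$ but not in any stronger
Sobolev norm. This is why we obtain growth only in the norm in which the
data are measured.

\begin{quest}
Is $\norm{\nabla\omega(t)}_{L^\infty}$ unbounded for generic data in $\U$?
\end{quest}

Generic unboundedness on all of $H^s$ would follow from the density of
$\U$. By Lemma~\ref{lem_closure}, this is a weak form of the smooth
closing lemma, asking for a single closed orbit. Taubes's theorem provides
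one when the vorticity is a rescaled Reeb field.

\begin{quest}
Can every smooth nonvanishing vorticity field on a closed three-manifold
be approximated in $C^\infty$ by vorticity fields with a closed line?
\end{quest}

% ************************************************************************
\end{document}
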